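\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Mgf}{\mathsf{M}}
\newcommand{\Fgf}{\mathsf{F}}
\newcommand{\Hgf}{\mathsf{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf{v}}

\title{Planar maps with prescribed vertex and face degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count planar maps with weights on both the vertex degrees and the face degrees, known in physics as dually weighted graphs. For arbitrary weights we characterise the generating function by two functional equations. When the weights satisfy linear recurrences of orders $d$ and $d'$, for instance when the degrees are bounded, we solve these equations by continuation across a cut, adapting the solution of the six-vertex model by Kostov and by Elvey Price and Zinn-Justin. The generating function is always differentially algebraic. It is algebraic for all weights of the given orders if and only if $1/d+1/d'>1/2$. The results extend to genus $0$ covers of the sphere with any number of branch points.
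\end{abstract}

\maketitle

\section{Introduction}

We study the generating function of rooted planar maps, counted by edges, in which a vertex of degree $k$ has weight $p_k$ and a face of degree $k$ has weight $q_k$. Loops and multiple edges are allowed. The problem is classical when one of the two sequences is constant. When both vary, it has been solved only for special families of weights.

Say that a complex sequence $(p_k)_{k\ge1}$ has \emph{order at most $d$} if there are constants $c_1,\dots,c_d$, possibly zero, such that
\[
p_{k+d}=c_1p_{k+d-1}+\dots+c_dp_k\qquad(k\ge1).
\]
Examples are all sequences supported on $\{1,\dots,d\}$, the indicator of $\{k\ge d\}$, and the indicator of the multiples of $d$. The indicator of any ultimately periodic set has finite order. A series is \emph{D-algebraic} if it satisfies a non-trivial polynomial differential equation, and \emph{D-finite} if it satisfies a linear one with polynomial coefficients. Our result for maps is as follows.

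\begin{Theorem}\label{thm:maps}
If the vertex weights have order at most $d$ and the face weights have order at most $d'$, then the generating function of rooted planar maps is D-algebraic. If moreover
\[
\frac1d+\frac1{d'}>\frac12,
\]
then it is algebraic. For every other pair $(d,d')$, there are such weights, with values in $\{0,1\}$, for which it is not D-finite.
\end{Theorem}

For example, triangulations of maximum degree at most $7$ have a D-algebraic generating function. The $5$-regular maps with no face of degree $1$ or $2$ have an algebraic one.

The proof works in a more symmetric setting. Fix $m\ge3$. A \emph{constellation} of size $n$ is a tuple $\sigma=(\sigma_1,\dots,\sigma_m)$ of permutations of $\{1,\dots,n\}$ which generates a transitive group and satisfies $\sigma_1\cdots\sigma_m=1$. It encodes a cover of the sphere with $m$ branch points \cite{LZ}. It has genus $g$ if the total number of cycles is $(m-2)n+2-2g$, and it is \emph{planar} if $g=0$. Give each $k$-cycle of $\sigma_j$ the weight $p_{j,k}$, and let $w(\sigma)$ be the product of the weights of all cycles. The generating function of rooted planar constellations is
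\[
\Mgf(t)=\sum_{n\ge1}\frac{t^n}{(n-1)!}\sum_{\sigma\text{ planar of size }n}w(\sigma).
\]
Maps are the case $m=3$, $p_{3,k}=\delta_{k,2}$, with $t^2$ counting edges. We write $D=t\,\frac{d}{dt}$.

\begin{Theorem}\label{thm:main}
Fix positive integers $d_1,\dots,d_m$, and consider weights such that each sequence $(p_{j,k})_{k\ge1}$ has order at most $d_j$.
\begin{enumerate}
\item[(i)] There is a non-zero polynomial $\Phi$ with constant coefficients such that
\[
\Phi(\Mgf,D\Mgf,\dots,D^K\Mgf)=0
\]
for all such weights.
\item[(ii)] If $\sum_j(1-1/d_j)<2$, then $\Mgf(t)$ is algebraic for all such weights.
\item[(iii)] If $\sum_j(1-1/d_j)\ge2$, then $\Mgf(t)$ is not D-finite for some such weights with values in $\{0,1\}$.
\end{enumerate}
\end{Theorem}

Part (i) is obtained by elimination from an explicit differential system, given in Section~\ref{sec:DE}. We do not carry out the elimination, and we do not derive asymptotics.

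The case $d=1$ of Theorem~\ref{thm:maps} is classical \cite{BC,BDG}. For constellations, the theory of weighted double Hurwitz numbers covers the case where at most two of the $d_j$ exceed $1$ \cite{ACEH,BCCG}. Bernardi \cite{Ber} proved algebraicity for non-separable triangulations of minimum degree $3$, $4$ or $5$. Noy, Requil\'e and Ru\'e \cite{NRR} counted $4$-regular maps with control over faces of degree $2$. These two works lie in the range $1/d+1/d'>1/2$, although they also treat connectivity conditions that we do not. For tilings with a fixed number of curvature defects, the generating functions are (quasi)modular forms \cite{EO,ES,Eng}.

The closest earlier work on the general problem is in physics. Di Francesco and Itzykson \cite{DI} wrote the partition function as a sum over characters. Kazakov, Staudacher and Wynter \cite{KSWa,KSWb,KSWc} derived saddle point equations for such sums. They solved these equations non-rigorously, with elliptic functions, for some families of quadrangulations with even vertex degrees. See \cite{KL,Budd} for more recent work on maps with constrained curvature. Our functional equations are a rigorous and general counterpart of their saddle point equations. To our knowledge, the nature of the generating function for general bounded degrees was not known.

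Our method comes from the solution of the six-vertex model on planar maps by Kostov \cite{Kos}, made rigorous by Elvey Price and Zinn-Justin \cite{EZ}. There, the sum of the two boundary values of an unknown function on a cut is tied to its values elsewhere. This relation is read as a rule for gluing sheets, and on the glued surface the function is determined by its poles. Algebraic relations appear when a certain rotation has finite order. Here $\log Y$, for a function $Y$ defined below, satisfies a relation of the same kind. The gluing now generates the reflection group of a star-shaped diagram with arms of lengths $d_j-1$, and the algebraic cases are those in which this group is finite.

Reflection groups have been used in this way for other models, in particular by Kostov \cite{KosADE}, Nekrasov and Pestun \cite{NP}, and Borot and Eynard \cite{BE}. Equation \eqref{eq:B} has the same shape as the limit shape equations of \cite{NP}. The system \eqref{eq:DE} is the Darboux--Egorov system, and its derivation follows the pattern familiar from Hurwitz spaces \cite{Dub}.

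The paper is organised as follows. Section~\ref{sec:eqs} establishes the functional equations for arbitrary weights. In Section~\ref{sec:cut} we show that for small $t$ the solution has a single cut, and we continue it across this cut. Section~\ref{sec:DE} derives the differential system and proves Theorem~\ref{thm:main}(i). Section~\ref{sec:alg} treats finite groups and proves (ii). In Section~\ref{sec:cases} we compute the borderline examples which prove (iii), and we deduce Theorem~\ref{thm:maps}.

\section{Functional equations for $\Mgf(t)$}\label{sec:eqs}

In this section the $p_{j,k}$ are indeterminates, and $R$ is the ring generated over $\QQ$ by them and by the $p_{j,1}^{-1}$. We write $\partial_{j,k}=\partial/\partial p_{j,k}$. Let $\Fgf_g$ be the sum of $t^nw(\sigma)/n!$ over all constellations of genus $g$. Put $\Fgf=\Fgf_0$, so that $\Mgf=D\Fgf$. We introduce the series
\[
P_j(u)=\sum_{k\ge1}p_{j,k}u^k,\qquad
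\Hgf_j(u)=P_j(u)+\sum_{k\ge1}k\,(\partial_{j,k}\Fgf)\,u^{-k}.
\]
The coefficient of $u^{-k}$ in $\Hgf_j$ counts rooted planar constellations whose root lies in a $k$-cycle of $\sigma_j$, this cycle being unweighted. It is $O(t^k)$, so $\Hgf_j\in R((u))[[t]]$.

There is a unique $U_j(x)\in R((x))[[t]]$ which reduces modulo $t$ to the compositional inverse of $P_j$ and satisfies $\Hgf_j(U_j(x))=x$. Here substitution is defined by expanding in $t$. Splitting $\log(p_{j,1}U_j/x)$ into negative and non-negative powers of $x$ gives a unique factorisation
\begin{equation}\label{eq:WH}
U_j=\frac{Y_j}{V_j},\qquad Y_j\in x+tR[x^{-1}][[t]],\qquad V_j\text{ a unit of }R[[x,t]].
\end{equation}
The change of variable $u=U_j(x)$ gives $[u^0]\Hgf_j^N=[x^{-1}]\,x^NU_j'/U_j$. Since $[u^0]\Hgf_j=0$ and $[u^0]\Hgf_j^2=2\Mgf$, we obtain
\begin{equation}\label{eq:logY}
\log\frac{Y_j}{x}=-\sum_{N\ge1}\frac{[u^0]\Hgf_j^N}{N}\,x^{-N}=-\frac{\Mgf}{x^2}+O(x^{-3}).
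\end{equation}

We will prove the following two equations:
\begin{gather}
Y_1=Y_2=\dots=Y_m=:Y,\label{eq:A}\\
Y+\frac{t\,V_1\cdots V_m}{Y}\in R[[x,t]].\label{eq:B}
\end{gather}
First we note that they characterise the series.

\begin{Lemma}
Equations \eqref{eq:A} and \eqref{eq:B} have at most one solution with $\Hgf_j\in P_j+tu^{-1}R[u^{-1}][[t]]$ for all $j$.
\end{Lemma}

\begin{proof}
Suppose that two solutions agree modulo $t^n$. Then so do their series $Y$ and $V_j$. As $[u^0]\Hgf_j=0$, the series $Y-x$ has only negative powers of $x$. By \eqref{eq:B}, the two series $Y$ therefore agree modulo $t^{n+1}$. Let $f\in u^{-1}R[u^{-1}]$ be the coefficient of $t^n$ in the difference of the two series $\Hgf_j$. The first equality in \eqref{eq:logY} gives $[u^0]P_j^Nf=0$ for all $N$. If $f$ were non-zero, taking $N$ to be its degree in $u^{-1}$ would give a contradiction.
\end{proof}

\begin{Lemma}\label{lem:A}
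The constant term $[u^0]\Hgf_j^N$ does not depend on $j$. Equivalently, \eqref{eq:A} holds.
\end{Lemma}

\begin{proof}
Let $s_\lambda(p)$ be the Schur function, written in terms of power sums $p=(p_k)$. The exponential formula and Frobenius' formula for counting factorisations \cite[Appendix A]{LZ} give
\[
Z:=\exp\Big(\sum_{g\ge0}\hbar^{2g-2}\Fgf_g\Big)
=\sum_\lambda t^{|\lambda|}\Big(\frac{\hbar^{|\lambda|}\,|\lambda|!}{\dim\lambda}\Big)^{m-2}\prod_{j=1}^m s_\lambda\big((p_{j,k}/\hbar)_{k\ge1}\big).
\]
For an indeterminate $z$, every Schur function is an eigenvector of the operator
\[
f(p)\mapsto[u^0]\exp\Big(\sum_{k\ge1}\frac{1-z^{-k}}{k}\,p_ku^k\Big)\,f\big((p_k+(z^k-1)u^{-k})_{k\ge1}\big).
\]
This is Macdonald's operator \cite[VI.4]{Mac}, in the form given in \cite{AMOS}, with both Macdonald parameters equal to $z$. Applying it to $Z$ in the variables $p_{j,k}/\hbar$ therefore gives a result independent of $j$.

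Set $z=e^{s\hbar}$ and divide by $Z$. The exponential prefactor becomes $\exp(sP_j(u)+O(\hbar))$. Each $p_{j,k}$ is shifted by $\hbar^2sku^{-k}+O(\hbar^3)$, which multiplies $Z$ by
\[
\exp\Big(s\sum_kk\,(\partial_{j,k}\Fgf)\,u^{-k}+O(\hbar)\Big).
\]
Taking the coefficient of $\hbar^0$, we see that $[u^0]\exp(s\Hgf_j(u))$ does not depend on $j$.
\end{proof}

\begin{Lemma}\label{lem:B}
Equation \eqref{eq:B} holds.
\end{Lemma}

\begin{proof}
We find derivations which annihilate the left-hand side, and use them to reduce to a special case.

\emph{The derivations.} For $j\ge2$ and $N\ge2$, consider the derivation
\[
X=X_{j,N}=\sum_{k\ge1}k\big([u^k]\Hgf_1^N\big)\partial_{1,k}-\sum_{k\ge1}k\big([u^k]\Hgf_j^N\big)\partial_{j,k}
\]
of $R[[t]]$, acting coefficientwise on series in $u$ or $x$. We claim that
\begin{equation}\label{eq:flow}
X\Hgf_1=u\,\partial_u(\Hgf_1^N),\qquad X\Hgf_j=-u\,\partial_u(\Hgf_j^N),\qquad X\Hgf_i=0\quad(i\ne1,j).
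\end{equation}
For the non-negative powers of $u$, this is the definition of $X$. For the negative powers, apply $\partial_{i,l}$ to the identity $[u^0]\Hgf_1^{N+1}=[u^0]\Hgf_j^{N+1}$ of Lemma~\ref{lem:A}. This gives
\[
\delta_{i,1}[u^{-l}]\Hgf_1^N-\delta_{i,j}[u^{-l}]\Hgf_j^N+X(\partial_{i,l}\Fgf)=0.
\]
Multiplied by $l$, this is the coefficient of $u^{-l}$ in \eqref{eq:flow}.

Applying $X$ to $\Hgf_i(U_i)=x$, we deduce that $XU_i/U_i$ equals $-Nx^{N-1}$ for $i=1$, equals $Nx^{N-1}$ for $i=j$, and is $0$ otherwise. By \eqref{eq:WH}, it follows that $XY=0$ and $X(V_1\cdots V_m)=0$. Hence $X$ annihilates the left-hand side of \eqref{eq:B}.

\emph{The special case.} Set $p_{j,k}=0$ for all $j,k\ge2$, and put $T=t\,p_{2,1}\cdots p_{m,1}$. In a constellation contributing to $\Hgf_j$, all cycles of $\sigma_2,\dots,\sigma_m$ are now fixed points, except possibly the root cycle. By transitivity,
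\[
\Hgf_1(u)=P_1(u)+\frac Tu,\qquad \Hgf_j(u)=p_{j,1}u+P_1\Big(\frac{T}{p_{j,1}u}\Big)\quad(j\ge2).
\]
For $j\ge2$, the series $y=p_{j,1}U_j$ satisfies $y=x-P_1(T/y)$, so it lies in $x+tR[x^{-1}][[t]]$. Hence $y=Y$ and $V_j=p_{j,1}$.

It follows that $U_1$ and $T/Y$ are two distinct roots $u$ of $uP_1(u)-xu+T$. By Weierstrass preparation, this series is a unit of $R[[u,x,t]]$ times a monic quadratic polynomial in $u$ over $R[[x,t]]$. So $U_1+T/Y\in R[[x,t]]$. The left-hand side of \eqref{eq:B} equals $V_1(U_1+T/Y)$, which proves \eqref{eq:B} in this case.

\emph{The reduction.} Suppose that some negative power of $x$ has a non-zero coefficient in \eqref{eq:B}. Let $f\in R$ be the lowest non-zero coefficient of this series in $t$. Then $f$ is annihilated by the reduction of each $X_{j,N}$ modulo $t$.

Grade $R$ by the total degree in the $p_{j,k}$ with $j,k\ge2$. Modulo $t$, the derivation $X_{j,N}$ equals $-Np_{j,1}^N\partial_{j,N}$ plus terms which do not lower the degree. So the lowest homogeneous component of $f$ is annihilated by every $\partial_{j,N}$ with $j,N\ge2$, and therefore has degree $0$. But the component of degree $0$ vanishes by the special case.
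\end{proof}

\section{Continuation across the cut}\label{sec:cut}

\subsection{The one-cut property}
We now take the complex weights $p_{j,k}=\sum_{i=1}^{d_j}a_{j,i}\alpha_{j,i}^k$, so that
\[
P_j(u)=\sum_{i=1}^{d_j}\frac{a_{j,i}\alpha_{j,i}u}{1-\alpha_{j,i}u}.
\]
We work near a point of the parameter space with the following properties:
\begin{itemize}
\item each $P_j$ has $d_j$ simple poles and $2d_j-2$ simple critical points;
\item the critical values of all the $P_j$, the numbers $b_j=P_j(\infty)$ and the number $0$ are pairwise distinct.
\end{itemize}
To obtain such a point, take rational functions of degrees $d_j$ with $2d_j-2$ distinct critical values, and compose them on both sides with generic M\"obius maps, subject to $P_j(0)=0$. Note that $p_{j,1}\neq0$. General weights will be recovered by density.

Choose $r>0$ such that the disc $|x|\le3r$ contains no critical value and no $b_j$. Let $\mathcal A$ be the annulus $r<|x|<2r$. Fix a path from $\infty$ to $\mathcal A$ in $|x|>r$ which avoids these values. Number the poles so that, along this path, the solution of $P_j(u)=x$ starting at $1/\alpha_{j,1}$ becomes the solution which vanishes at $x=0$.

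Multiplying $\alpha_{j,1},\dots,\alpha_{j,d_j}$ by a constant has the same effect on $\Mgf$ as multiplying $t$ by that constant. We may therefore set $\alpha_{j,1}=1$ for all $j$.

The number of rooted planar constellations of size $n$ grows at most exponentially \cite{BMS}. So for small $t$, outside any fixed neighbourhood of $u=0$, the series $\Hgf_j-P_j$ converges, is uniformly $O(t)$, and vanishes at $u=\infty$. By Rouch\'e's theorem, for $|x|>r$ the equation $\Hgf_j(u)=x$ has $d_j$ solutions $u_{j,i}(x)$ close to those of $P_j(u)=x$. We label them by $u_{j,i}(\infty)=1/\alpha_{j,i}$. They have the following properties.
\begin{itemize}
\item They do not vanish. One of them has a simple pole at $b_j$, and there are no other poles.
\item They branch only at $2d_j-2$ simple critical values of $\Hgf_j$, which are close to those of $P_j$.
\item After continuation along the fixed path, they are single-valued on $\mathcal A$. There $u_{j,1}$ is the sum of the series $U_j$. The others extend to holomorphic functions without zeros on $|x|<2r$.
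\end{itemize}
The Laurent splitting on $\mathcal A$ commutes with expansion in $t$. So $Y/x$ is holomorphic and non-zero for $r<|x|\le\infty$, and each $V_j$ is holomorphic and non-zero for $|x|<2r$.

\begin{Lemma}\label{lem:onecut}
For small $t=\tau^2\ne0$, the function $Y$ extends to a two-valued function on $|x|<2r$. It has exactly two branch points
\[
e_\pm=\pm2\tau\sqrt{p_{1,1}\cdots p_{m,1}}+O(\tau^2),
\]
which are holomorphic in $\tau$ and the other parameters at $\tau=0$. Its two values $Y$ and $Y^*$ differ by a square root of a function with simple zeros at $e_\pm$, and
\begin{equation}\label{eq:glue}
YY^*=t\,V_1\cdots V_m.
\end{equation}
\end{Lemma}

\begin{proof}
Put $\Theta=V_1\cdots V_m$. By \eqref{eq:B}, $\chi=Y+t\Theta/Y$ is holomorphic for $|x|<2r$, and $Y^2-\chi Y+t\Theta=0$. At $t=0$ we have $\chi=x$ and $\Theta(0)=\prod_jp_{j,1}$. The discriminant is the product of the two functions $\chi\mp2\tau\sqrt\Theta$. Each has exactly one zero, which is simple and is given by the implicit function theorem.
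\end{proof}

\subsection{The monodromy group}
Equation \eqref{eq:glue} is our gluing rule. To state it linearly, let $E$ be the complex vector space with basis $\eps_0$ and $\eps_{j,i}$, for $1\le j\le m$ and $1\le i\le d_j$. We write $\xi_0,\xi_{j,i}$ for the coordinates, and give $E$ the symmetric bilinear form
\[
\langle\xi,\xi'\rangle=\sum_{j,i}\xi_{j,i}\xi'_{j,i}-(m-2)\xi_0\xi_0'.
\]
A vector $\rho$ with $\langle\rho,\rho\rangle=2$ defines the reflection $s_\rho(\xi)=\xi-\langle\rho,\xi\rangle\rho$, which preserves the form. Let $\cW$ be the group generated by the reflections in the vectors
\[
\rho_0=\eps_0+\sum_j\eps_{j,1}\qquad\text{and}\qquad\eps_{j,i+1}-\eps_{j,i}.
\]
Their Dynkin diagram is a star with arms of lengths $d_j-1$. The reflections of the second kind generate the group $\prod_jS_{d_j}$ of permutations of the coordinates within each arm.

Define the vector $\bv(x)$ near $x=\infty$ by its coordinates
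\[
v_0=Y,\qquad v_{1,i}=u_{1,i}/t,\qquad v_{j,i}=u_{j,i}\quad(j\ge2).
\]
Let $L=\log\bv$, taken coordinatewise, with values in $E$. The elements of $\cW$ are integer matrices, so they act on $\bv$ by monomial transformations. Let $e_1,\dots,e_\nu$ be the points $e_\pm$ together with the critical values of all the $\Hgf_j$ found above. Thus
\[
\nu=2+\sum_j(2d_j-2).
\]
Fix disjoint paths from $\infty$ to the $e_k$. The corresponding loops generate the fundamental group of $\PP^1\setminus\{e_1,\dots,e_\nu\}$.

\begin{Proposition}\label{prop:mono}
The vector $\bv$ continues meromorphically along every path in $\PP^1\setminus\{e_1,\dots,e_\nu\}$, and the following hold.
\begin{enumerate}
\item[(a)] Continuation along a loop $\gamma$ acts by an element $w_\gamma\in\cW$, which is locally constant in the parameters. These elements generate $\cW$.
\item[(b)] On every branch, the coordinates of $\bv$ have zeros and poles only over $b_1,\dots,b_m$ and $\infty$.
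\item[(c)] Along the path to $e_k$, the local monodromy is a reflection $s_{\rho_k}$. With $z_k=\sqrt{x-e_k}$, we have
\[
L=A_k(x)+z_kB_k(x)\rho_k,
\]
where $A_k$ and $B_k$ are holomorphic near $e_k$, jointly with the parameters, and $\kappa_k:=B_k(e_k)\ne0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
In $|x|>r$, the function $Y$ is single-valued and the $u_{j,i}$ are permuted within each arm. For each $j$, this monodromy is transitive and generated by transpositions, so it is all of $S_{d_j}$. Different arms have different branch points, so we obtain $\prod_jS_{d_j}$.

In $|x|<2r$, the $u_{j,i}$ with $i\ge2$ are single-valued, and $u_{j,1}=Y/V_j$. A turn around $e_+$ or $e_-$ therefore multiplies $v_0$ and every $v_{j,1}$ by
\begin{equation}\label{eq:ratio}
\frac{Y^*}{Y}=\frac{tV_1\cdots V_m}{Y^2}=\frac{v_0^{\,m-2}}{v_{1,1}\cdots v_{m,1}}=e^{-\langle\rho_0,L\rangle}.
\end{equation}
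This is the action of $s_{\rho_0}$.

Both actions are trivial on the loop around $\mathcal A$. By van Kampen's theorem they define a representation of the whole fundamental group. Monomial transformations commute with analytic continuation, so we get the continuation along all paths, and (a).

Statements (b) and (c) are preserved by $\cW$, so it suffices to check them on the branches just described. For (b), note that neither $Y$ nor $Y^*$ vanishes in the disc, by \eqref{eq:glue}. For (c), at a critical value of $\Hgf_j$, two of the $u_{j,i}$ are exchanged, and their difference vanishes to first order in $z_k$. At $e_\pm$ the same is true of $Y$ and $Y^*$.
\end{proof}

\subsection{The singular points as coordinates}
It is convenient to add a parameter $x_0$, close to $0$, and to replace $\bv(x)$ by $\bv(x-x_0)$. This adds $x_0$ to every $e_k$ and $b_j$, and we keep the same names for the translated points. Our \emph{parameters} are now $\tau$, $x_0$, the $a_{j,i}$, and the $\alpha_{j,i}$ with $i\ge2$. There are $\nu+m$ of them.

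They can be read off from $L$ at infinity, and so can $\Mgf$. Indeed, $\alpha_{j,i}u_{j,i}=1-a_{j,i}/x+O(x^{-2})$. Together with \eqref{eq:logY}, this gives
\[
L=\eps_0\log x+L_0+L_1x^{-1}+L_2x^{-2}+\cdots,
\]
where
\begin{equation}\label{eq:infty}
\begin{gathered}
L_0=-\sum_i\log(t\alpha_{1,i})\,\eps_{1,i}-\sum_{j\ge2}\sum_i\log(\alpha_{j,i})\,\eps_{j,i},\\
L_1=-x_0\eps_0-\sum_{j,i}a_{j,i}\eps_{j,i},\qquad
(L_2)_0=-\Mgf-\tfrac12x_0^2.
\end{gathered}
\end{equation}

\begin{Lemma}\label{lem:coord}
The functions $e_1,\dots,e_\nu,b_1,\dots,b_m$ are local coordinates on the parameter space near $\tau=0$.
\end{Lemma}

\begin{proof}
Their number equals the number of parameters. Let $\delta$ be a tangent vector at $\tau=0$ which annihilates all of them. From $\delta e_\pm=0$ we get $\delta x_0=\delta\tau=0$.

The rational function $\delta P_j$ then vanishes at the $2d_j-2$ critical points of $P_j$, at $\infty$ and at $0$. It has at most $2d_j-1$ poles, counted with multiplicity, because $\alpha_{j,1}$ is fixed. So $\delta P_j=0$, and hence $\delta=0$.
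\end{proof}

From now on the parameters range over a small polydisc $\Omega$ in this neighbourhood, on which $\tau\ne0$. We fix determinations of the logarithms and of the $z_k$ over $\Omega$.

\section{Differential equations}\label{sec:DE}

In \cite{EZ}, the glued surface is a torus, and functions on it are identified from their poles. We need a substitute for this principle which holds for every $\cW$.

Call a \emph{section} a germ $G$ of a holomorphic $E$-valued function at $x=\infty$ with the following properties:
\begin{itemize}
\item it continues holomorphically along all paths in $\PP^1\setminus\{e_1,\dots,e_\nu\}$, with linear monodromy $w_\gamma$;
\item it is meromorphic in $z_k$ at each $e_k$.
\end{itemize}
Since $\cW$ preserves the form, the pairing $\langle G,\tilde G\rangle$ of two sections is a rational function of $x$.

A section is \emph{simple} if it has at most a simple pole in each $z_k$. As the local monodromy is $s_{\rho_k}$, a simple section has near $e_k$ the form
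\begin{equation}\label{eq:local}
G=G^\perp(x)+\big(r_k(G)z_k^{-1}+c_k(G)z_k+O(z_k^3)\big)\rho_k,
\end{equation}
where $G^\perp$ is holomorphic and orthogonal to $\rho_k$. A section is \emph{normalised} if $G(\infty)$ lies in the subspace
\[
E_\infty=\{\xi:\xi_0=\xi_{2,1}=\dots=\xi_{m,1}=0\}.
\]

Let $\partial_k$ be the derivative with respect to $e_k$, with $x$, the $b_j$ and the other $e_l$ fixed. This makes sense by Lemma~\ref{lem:coord}. A prime denotes the derivative with respect to $x$. Define
\begin{equation}\label{eq:Gk}
G_k=-\frac{2}{\kappa_k}\,\partial_kL.
\end{equation}
The monodromy of $L$ is $w_\gamma$ up to additive constants in $2\pi i\,\ZZ^{\dim E}$, which $\partial_k$ removes. At $b_j$ and at $\infty$, the singular part of $L$ is a constant vector times $\log(x-b_j)$ or $\log x$, which $\partial_k$ also removes. By Proposition~\ref{prop:mono}(c) and \eqref{eq:infty}, $G_k$ is therefore a normalised simple section with $r_l(G_k)=\delta_{k,l}$.

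\begin{Lemma}\label{lem:liouville}
Every normalised simple section $G$ equals $\sum_kr_k(G)G_k$.
\end{Lemma}

\begin{proof}
It suffices to show that a normalised section without poles is zero.

Let $G$ be any section without poles. By \eqref{eq:local}, the rational function $\langle G,G_k'\rangle$ is holomorphic at $e_l$ for $l\neq k$, and has a simple pole at $e_k$ with residue $-c_k(G)$. It is $O(x^{-2})$ at infinity. Hence $c_k(G)=0$ for all $k$, so $G'$ is again a section without poles.

By iteration, no derivative of $G$ has a pole. So $G$ is even in each $z_k$, hence single-valued, and it is constant by Liouville's theorem. Its value is fixed by $\cW$, which means that $\xi_{j,i}=\xi_{j,1}$ for all $i,j$ and $\sum_j\xi_{j,1}=(m-2)\xi_0$. The only such vector in $E_\infty$ is $0$.
\end{proof}

For $k\ne l$, put $\beta_{kl}=c_l(G_k)$.

\begin{Proposition}\label{prop:system}
The sections $G_k$ satisfy
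\begin{align}
\partial_lG_k&=-\tfrac12\beta_{kl}G_l\qquad(l\ne k),\label{eq:G1}\\
\partial_kG_k+G_k'&=\tfrac12\sum_{l\ne k}\beta_{kl}G_l,\label{eq:G2}\\
(x-e_k)G_k'&=-\tfrac12G_k+\tfrac12\sum_{l\ne k}(e_l-e_k)\beta_{kl}G_l.\label{eq:G3}
\end{align}
For $k\neq i$, the coefficients satisfy
\begin{equation}\label{eq:DE}
\partial_l\beta_{ki}=-\tfrac12\beta_{kl}\beta_{li}\quad(l\ne k,i),\qquad
\sum_l\partial_l\beta_{ki}=0,\qquad
\sum_le_l\partial_l\beta_{ki}=-\beta_{ki}.
\end{equation}
Finally, fix a path from $\infty$ to each $b_j$ within the exterior region of Section~\ref{sec:cut}, and let $v_{j,i_j}$ be the coordinate which has a pole at its end. Then
\begin{equation}\label{eq:kappa}
\kappa_k=\sum_{j=1}^m\langle\eps_{j,i_j},G_k(b_j)\rangle.
\end{equation}
\end{Proposition}

\begin{proof}
The left-hand sides of \eqref{eq:G1}--\eqref{eq:G3} are normalised simple sections. For \eqref{eq:G2}, this uses the fact that $\partial_k+\partial_x$ annihilates $z_k$. Their residues are read off from \eqref{eq:local}, using $z_l'=-\partial_lz_l=1/(2z_l)$. Lemma~\ref{lem:liouville} then gives the three identities.

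The coefficient of $z_i\rho_i$ in \eqref{eq:G1} is the first equation of \eqref{eq:DE}. Combining \eqref{eq:G1}--\eqref{eq:G3} gives
\[
\Big(\partial_x+\sum_l\partial_l\Big)G_k=0,\qquad
\Big(x\partial_x+\sum_le_l\partial_l\Big)G_k=-\tfrac12G_k.
\]
These two operators send $z_i$ to $0$ and to $z_i/2$ respectively. Taking the coefficient of $z_i\rho_i$ gives the other two equations of \eqref{eq:DE}.

For \eqref{eq:kappa}, consider the rational function $\langle G_k,L'\rangle$. Its finite poles are at most at $e_k$, with residue $\kappa_k$, and at each $b_j$, with residue $-\langle\eps_{j,i_j},G_k(b_j)\rangle$. It is $O(x^{-2})$ at infinity, because $G_k(\infty)$ is orthogonal to $\eps_0$. So the residues sum to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Write $G_k=\sum_{n\ge0}G_{k,n}x^{-n}$ at infinity. Let $\mathbb L$ be the field of meromorphic functions on $\Omega$ generated over $\CC$ by the $e_k$, $b_j$ and $\beta_{kl}$, and by the coordinates of
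\[
G_k(b_j),\quad G_{k,0},\quad G_{k,1},\quad G_{k,2},\quad \exp(L_0),\quad L_1,\quad L_2.
\]
Here the exponential is taken coordinatewise. This field is finitely generated. We check that it is stable under every $\partial_l$.
\begin{itemize}
\item The first equation of \eqref{eq:DE} gives $\partial_l\beta_{ki}$ for $l\ne k,i$. The other two determine $\partial_k\beta_{ki}$ and $\partial_i\beta_{ki}$, since $e_k\ne e_i$.
\item Equations \eqref{eq:G1}--\eqref{eq:G3} at $x=b_j$ give the derivatives of $G_k(b_j)$.
\item Equations \eqref{eq:G1} and \eqref{eq:G2}, expanded at infinity, give those of $G_{k,0}$, $G_{k,1}$ and $G_{k,2}$.
\item By \eqref{eq:kappa} we have $\kappa_l\in\mathbb L$, and by \eqref{eq:Gk} we have $\partial_lL_n=-\frac12\kappa_lG_{l,n}$.
\end{itemize}

By \eqref{eq:infty}, $\mathbb L$ contains $\Mgf$, $t$, $x_0$ and all the $a_{j,i}$ and $\alpha_{j,i}$. The derivation $D=t\,\partial_t$ fixes the other parameters, hence also the $b_j$. So $D=\sum_k\lambda_k\partial_k$ for some functions $\lambda_k$. Applying this identity to $t$, $x_0$, the $a_{j,i}$ and the $\alpha_{j,i}$ gives a linear system for the $\lambda_k$ with coefficients in $\mathbb L$. It has rank $\nu$ by Lemma~\ref{lem:coord}. Therefore $\lambda_k\in\mathbb L$, and $\mathbb L$ is stable under $D$.

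Let $K$ be the transcendence degree of $\mathbb L$ over $\CC$. Then $\Phi(\Mgf,D\Mgf,\dots,D^K\Mgf)=0$ on $\Omega$ for some non-zero polynomial $\Phi$ over $\CC$. By analytic continuation this is an identity of power series in $t$. Its coefficients are polynomials in the $a_{j,i}$ and $\alpha_{j,i}$, so they vanish identically. The identity is invariant under rescaling $t$, so we may drop the normalisation $\alpha_{j,1}=1$.

Finally, a sequence of order at most $d$ is specified by $d$ recurrence coefficients and $d$ initial values. The coefficients of $\Mgf$ are polynomials in these data. Sequences of the form $\sum_{i=1}^da_i\alpha_i^k$ include all those whose recurrence has distinct non-zero characteristic roots, and these are dense. So the identity holds for all weights of the given orders.
\end{proof}

\section{Finite monodromy and algebraic solutions}\label{sec:alg}

In this section we assume that $\sum_j(1-1/d_j)<2$.

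\begin{Lemma}
The group $\cW$ is finite.
\end{Lemma}

\begin{proof}
The vectors defining $\cW$ lie in the subspace $E_0$ on which $\sum_i\xi_{j,i}=\xi_0$ for every $j$. For real $\xi\in E_0$, the Cauchy--Schwarz inequality gives
\[
\langle\xi,\xi\rangle\ge\Big(\sum_j\frac1{d_j}-(m-2)\Big)\xi_0^2.
\]
The constant on the right is positive. If $\xi_0=0$, the form is a sum of squares. So it is positive definite on the real points of $E_0$, and $E=E_0\oplus E_0^\perp$. The group $\cW$ acts trivially on $E_0^\perp$ and preserves the lattice of integer points of $E_0$. Hence it is finite.
\end{proof}

We use the following classical consequence of the Riemann existence theorem \cite[\S6.3]{Ser}. Let $\mathbb K$ be an algebraically closed subfield of $\CC$. A finite cover of $\PP^1$ which is unramified outside a finite set of $\mathbb K$-points has a model over $\mathbb K$.

\begin{Proposition}\label{prop:rigid}
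Fix a point of $\Omega$, and let $\mathbb K$ be the algebraic closure in $\CC$ of $\QQ(e_1,\dots,e_\nu,b_1,\dots,b_m)$. Then $\Mgf$ and all the parameters take values in $\mathbb K$ at this point.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:mono}, $\bv$ has finitely many branches. So its coordinates are rational functions on a compact connected curve $C$, and the cover $x:C\to\PP^1$ is ramified only over the $e_k$. Choose a model of this cover over $\mathbb K$. All points over the $e_k$, the $b_j$ and $\infty$ are $\mathbb K$-points.

By Proposition~\ref{prop:mono}(b), any Laurent monomial in the coordinates of $\bv$ has its divisor supported on $\mathbb K$-points. It is therefore a constant multiple of a function in $\mathbb K(C)$. Expand the coordinates of $\bv$ in $1/x$ at the point of $C$ given by the original branch at infinity. The ratios of the coefficients of each expansion lie in $\mathbb K$. Hence the coordinates of $L_1$ and $L_2$ lie in $\mathbb K$, and \eqref{eq:infty} gives $x_0,a_{j,i},\Mgf\in\mathbb K$.

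If a monomial takes the value $1$ at a $\mathbb K$-point, then it lies in $\mathbb K(C)$ itself. This applies to $v_{j,1}/v_{j,i}$, which equals $1$ at some point over a critical value of $\Hgf_j$, because the monodromy contains $S_{d_j}$. It also applies to the monomial \eqref{eq:ratio}, which equals $1$ at a point over $e_+$. The leading coefficients of these monomials at infinity are $\alpha_{j,i}$ and $t$. So these numbers lie in $\mathbb K$, and so does $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The field $\mathbb K$ has transcendence degree at most $\nu+m$, which is the number of parameters. So at each point of $\Omega$, the values of $t$, $x_0$, the $a_{j,i}$, the $\alpha_{j,i}$ with $i\ge2$, and $\Mgf$ satisfy a non-zero polynomial relation over $\QQ$. There are countably many such polynomials. By Baire's theorem, one of them vanishes on an open set, and hence identically. As $\Mgf$ does not depend on $x_0$, we may assume that the polynomial does not either. It must involve $\Mgf$, since the parameters are independent. Rescaling $t$ to restore the $\alpha_{j,1}$, we conclude that $\Mgf$ is algebraic over $\QQ(t,a,\alpha)$.

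Let $\theta$ be the list of all recurrence coefficients and initial values. As polynomials in $(a,\alpha)$, its entries are algebraically independent, and there are as many of them as there are variables $a_{j,i},\alpha_{j,i}$. Therefore $\QQ(a,\alpha)$ is algebraic over $\QQ(\theta)$. So $\Mgf\in\QQ[\theta][[t]]$ is a root of a non-zero polynomial with coefficients in $\CC[\theta,t]$.

To specialise $\theta_1$ to a value $c$, first divide this polynomial by the highest power of $\theta_1-c$ which divides it. The specialised polynomial is then non-zero and still annihilates $\Mgf$. Repeating this for each entry of $\theta$ completes the proof.
\end{proof}

\section{Particular cases}\label{sec:cases}

\subsection{The Euclidean cases}
Ignoring entries equal to $1$, the tuples with $\sum_j(1-1/d_j)=2$ are
\[
(2,2,2,2),\qquad(3,3,3),\qquad(2,4,4),\qquad(2,3,6).
\]
For each of them we count the simplest covers directly. Such counts are classical; see \cite{ES,Eng} for much more general results.

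Let $N\in\{2,3,4,6\}$ be the largest entry. Put $\Lambda=\ZZ[i]$ if $N\in\{2,4\}$, and $\Lambda=\ZZ[e^{2\pi i/3}]$ otherwise. Let $c_N(n)$ be the number of sublattices of index $n$ in $\Lambda$ which are invariant under the rotation of order $N$. Thus $c_2(n)$ is the sum of the divisors of $n$. For $N>2$, it is the number of ideals of norm $n$. The associated theta series $\sum t^{a^2+ab+b^2}$ and $\sum t^{a^2+b^2}$ are also those which appear in the cases $\gamma=1$ and $\gamma=0$ of \cite{EZ}.

\begin{Lemma}\label{lem:notD}
A series whose coefficient of $t^n$ is $n\,c_N(n)$ for all $n\equiv1\pmod N$ is not D-finite.
\end{Lemma}

\begin{proof}
Otherwise the subseries with $n\equiv1\pmod N$ is D-finite, and so has finitely many singularities. It has integer coefficients and radius of convergence $1$. By the P\'olya--Carlson theorem \cite{Car}, such a series either has the unit circle as a natural boundary or is rational with poles at roots of unity.

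Hence, for some multiple $Q$ of $N$, the number $n\,c_N(n)$ is a polynomial in $n$ for all large $n\equiv1\pmod Q$. There are infinitely many primes in this class. At these primes $c_N(n)$ equals $n+1$ if $N=2$, and $2$ otherwise. At their squares, it equals $n+\sqrt n+1$ or $3$ respectively. No polynomial fits both sets of values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
A tuple with $\sum_j(1-1/d_j)\ge2$ has a subtuple which dominates, up to order, one of the four above. For the indices outside this subtuple take $p_{j,k}=\delta_{k,1}$. This forces $\sigma_j=1$ and changes neither the count nor the genus. So we may assume that $(d_j)$ is one of the four tuples.

Let $p_{j,k}=1$ if $k\in\{1,d_j\}$, and $p_{j,k}=0$ otherwise. A rooted constellation of non-zero weight is then a rooted transitive action of the group
\[
\Gamma=\langle g_1,\dots,g_m\mid g_j^{d_j}=g_1\cdots g_m=1\rangle.
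\]
This is the group of maps $z\mapsto\zeta z+\lambda$ with $\zeta^N=1$ and $\lambda\in\Lambda$, and $g_j$ is a rotation of order $d_j$.

Take $n\equiv1\pmod N$. The number $f_j$ of fixed points of $\sigma_j$ is congruent to $1$ modulo $d_j$, so $f_j\ge1$. The planarity condition reads $\sum_jf_j(1-1/d_j)=2$, so it holds exactly when every $f_j$ is $1$. In that case a rotation of order $N$ has a fixed point, and so $\Lambda$ acts transitively. The action is thus the affine action on $\Lambda/\Lambda'$, for a unique invariant sublattice $\Lambda'$ of index $n$.

Conversely, let $\Lambda'$ be such a sublattice. For $\zeta\ne1$, the number $1-\zeta$ divides $N$, which is coprime to $n$. So $1-\zeta$ is invertible on $\Lambda/\Lambda'$, and each non-trivial rotation has exactly one fixed point. The constellation is therefore planar and has weight $1$. Any automorphism preserves the fixed point of $\sigma_1$ and so is trivial, which gives $n$ distinct rootings.

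Hence $[t^n]\Mgf=n\,c_N(n)$, and Lemma~\ref{lem:notD} applies.
\end{proof}

\subsection{Maps}
\begin{proof}[Proof of Theorem~\ref{thm:maps}]
The sequence $\delta_{k,2}$ has order $2$. So the first two statements are Theorem~\ref{thm:main}(i) and (ii) for the tuple $(d,d',2)$.

If $1/d+1/d'\le1/2$, then up to duality $(d,d')$ dominates $(6,3)$ or $(4,4)$. In the first case consider triangulations with vertex degrees in $\{2,6\}$, and let $\zeta=e^{2\pi i/3}$. In the second consider quadrangulations with vertex degrees in $\{2,4\}$, and let $\zeta=-1$.

Let $\Gamma$ be the group of orientation-preserving symmetries of the triangular or square tiling with vertex set $\Lambda$. Rooted maps with these degrees correspond to the finite index subgroups of $\Gamma$ in which every non-trivial rotation is centred at a vertex and has multiplier $\zeta^{\pm1}$. The map is planar exactly when the subgroup contains such a rotation.

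In that case, the centres form a coset of a $\zeta$-invariant sublattice $\Lambda''\subset\Lambda$, and the translations form the lattice $(1-\zeta)\Lambda''$. Each such coset arises from exactly one subgroup. If $\Lambda''$ has index $k$, it has $k$ cosets, and the map has $|1-\zeta|^2k$ edges. The two generating functions by edges are therefore
\[
\sum_{k\ge1}k\,c_3(k)\,t^{3k}\qquad\text{and}\qquad\sum_{k\ge1}k\,c_2(k)\,t^{4k}.
\]
Neither is D-finite, by Lemma~\ref{lem:notD}.
\end{proof}

For maps with $d,d'\ge3$, the algebraic pairs are those of the five Platonic solids. The pairs $\{3,3\}$, $\{3,4\}$ and $\{3,5\}$ give the Weyl groups $E_6$, $E_7$ and $E_8$. The last case covers all maps in which the vertex degrees are at most $5$, or at least $5$, or multiples of $5$, while the face degrees are at least $3$, or multiples of $3$. In all other cases in which the allowed vertex and face degrees form ultimately periodic sets, the generating function is still D-algebraic.

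\end{document}
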